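\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defe}{Definition}[section]
\theoremstyle{remark}
\newtheorem{exam}{\bf Example}[section]
\newtheorem{note}{\bf Note}[section]
\newtheorem{ntn}{\bf Notation}[section]
\newtheorem{ov}{\bf Overview}[section]
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\o{\otimes}\def\bx{\boxtimes}\def\n{\natural}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fj{\mathfrak j}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\La{\Lambda}\def\la{\lambda}\def\Ga{\Gamma}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\Ind}{Ind}
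\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Primitive ideals of the Belavin-Drinfeld quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the primitive spectrum of the quantized function algebra attached to an arbitrary Belavin-Drinfeld triple, for every complex reductive group and every $q$ which is not a root of unity. For $GL(n)$ these are the quantum groups defined by the GGS $R$-matrices. The torus-invariant prime ideals fall into finitely many strata, indexed by pairs of Weyl group elements, and each stratum is the invariant spectrum of a twisted reflection equation algebra. We deduce that the torus orbits of primitive ideals map onto an explicit space of closed twisted conjugacy classes with finite fibers, and that the Dixmier-Moeglin equivalence holds. This is the quantum counterpart of Yakimov's classification of symplectic leaves. The case of the trivial triple is due to Joseph and to Hodges, Levasseur and Toro.
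\end{abstract}

\maketitle

\section{Introduction}

Belavin and Drinfeld \cite{BD} showed that the non-skew-symmetric classical $r$-matrices of a simple Lie algebra are governed by combinatorial data, now called Belavin-Drinfeld triples. All of these $r$-matrices have explicit quantizations. Gerstenhaber, Giaquinto and Schack conjectured a formula for $\mathfrak{gl}(n)$ \cite{GGS}; Etingof, Schedler and Schiffmann constructed a twist in every type \cite{ESS}; and Schedler proved that the two agree \cite{S}. Thus every triple gives a Hopf algebra $A$ which deforms the functions on a reductive group $G$.

The study of the structure and representations of these algebras is proposed in \cite{ESS}. The basic problem is to find the primitive ideals of $A$, that is, the annihilators of its simple modules. The orbit method predicts that they resemble the symplectic leaves of $G$. Yakimov \cite{Y} classified the leaves for all triples, in terms of twisted conjugacy classes of smaller reductive groups.

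In this paper we prove the quantum version of that classification, for all $G$, all triples, all values of the continuous parameter, and all $q$ other than roots of unity. The statement is Theorem \ref{mt}, and Section 2 is devoted to its proof.

\begin{rem}
For the trivial triple, which gives the standard and multiparameter quantum groups, the primitive ideals were classified in \cite{HL}, \cite{Jo} and \cite{HLT}; see also \cite{GL}, \cite{BG}. We know of no classification for general triples. Hodges \cite{H} showed that the Cremmer-Gervais quantum $GL(n)$ maps onto a quantized enveloping algebra of $\mathfrak{gl}(n-1)$. He observed that any classification must therefore include one for enveloping algebras. In particular, the finiteness of the set of torus-invariant primes, on which the standard theory rests, is lost.
\end{rem}

\begin{rem}
The recursion in Section \ref{rec} quantizes one of B\'edard and Lusztig \cite{Be}, \cite{Lu2}, which also appears in \cite{Y}, \cite{LY} and \cite{PWZ}. Section \ref{bru} adapts Joseph's Demazure module argument \cite{Jo}. Section \ref{fin} proves a twisted form of Duflo's finiteness theorem \cite{D}. It follows the familiar plan of sending ideals to submodules of a Verma module; the untwisted quantum case is due to Joseph and Letzter (see \cite{Jo}).
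\end{rem}

\subsection{Belavin-Drinfeld triples and the ESS twist}

Let $G$ be a connected complex reductive group, not a torus. Let $\La$ be the character lattice of a maximal torus, $\Ga$ the set of simple roots, $W$ the Weyl group, $w_0$ its longest element, and $2\rho$ the sum of the positive roots. Fix a $W$-invariant rational symmetric form $(\,,)$ on $\La$ which vanishes on the characters of $G$ and has $(\alpha,\alpha)\in2\Z_{>0}$ for $\alpha\in\Ga$. Fix $\hbar\in\C\setminus\pi i\Q$ and put $q^x=e^{\hbar x}$.

Let $U=U_q(\mathfrak g)$, with $\Delta E_\alpha=E_\alpha\o q^\alpha+1\o E_\alpha$ and $\Delta F_\alpha=F_\alpha\o1+q^{-\alpha}\o F_\alpha$. All modules, submodules and module maps are $\La$-graded. All modules except Verma modules are locally finite. Let $\cC=\cC(\La,\Ga)$ be the category of $U$-modules, and let $V_\la$ be the simple module with highest weight vector $v_\la$. The universal $R$-matrix $\cR$ has first leg in $U^{\ge0}$, second leg in $U^{\le0}$, and Cartan part $q^\Omega$, where $\Omega=(\,,)$. It defines the braiding $c$ of $\cC$.

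\begin{defe}\cite{BD}
A {\sl Belavin-Drinfeld triple} consists of subsets $\Ga_1,\Ga_2\subset\Ga$ and an isometric bijection $T:\Ga_1\to\Ga_2$ such that every $\alpha\in\Ga_1$ is moved out of $\Ga_1$ by some power of $T$.
\end{defe}

The continuous parameter is a bilinear form $\zeta:\La\times\La\to\C$ such that
\begin{equation}\label{zeta}
\zeta(T\mu-\mu,\nu)=(\mu,\nu),\qquad \zeta(\nu,\mu-T\mu)=(\nu,T\mu)
\end{equation}
for $\mu\in\Z\Ga_1$ and $\nu\in\La$. The skew part of $-\zeta$ is the parameter $s$ of \cite{ESS} and \cite{S}, and every $s$ arises in this way.

As in \cite{ESS}, extend $T$ to the orthogonal map of the span of the roots which fixes the vectors orthogonal to all $\alpha-T\alpha$. Then extend $T$ to an endomorphism of $U^{\ge0}$ by $E_\alpha\mapsto E_{T\alpha}$, and $T^{-1}$ to an endomorphism of $U^{\le0}$ by $F_{T\alpha}\mapsto F_\alpha$. The remaining $E_\alpha$ and $F_\alpha$ go to zero. For large $m$ set
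\[
J_0=(T\o1)(\cR)\cdots(T^m\o1)(\cR)\,q^{-((T+\dots+T^m)\o1)\Omega},\qquad J=J_0\,q^{\zeta}.
\]

\begin{thm}\cite{ESS}\label{ess}
One has $J^{12,3}J^{12}=J^{1,23}J^{23}$. Moreover:

(a) $J_0-1$ is a sum of terms of total weight $T\beta-\beta$, with $0\ne\beta\in\Z_{\ge0}\Ga_1$. Apart from Cartan elements, their first legs involve only the $E_\alpha$ with $\alpha\in\Ga_2$, and their second legs only the $F_\alpha$ with $\alpha\in\Ga_1$.

(b) $J_0=(T\o1)(\cR J_0q^{-\Omega})=(1\o T^{-1})(\cR J_0q^{-\Omega})$.
\end{thm}

\begin{note}
In \cite{ESS}, $\mathfrak g$ is semisimple, $\hbar$ is formal, and the symmetric part of $\zeta$ is fixed. Two solutions of \eqref{zeta} differ by a form on $\La/(1-T)\Z\Ga_1$, and by (a) such a change preserves the cocycle identity. On finite-dimensional modules, that identity relates functions of $\hbar$ which are meromorphic with poles in $\pi i\Q$. So it holds for our $\hbar$.
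\end{note}

\begin{defe}
Let $A$ be the coalgebra of matrix coefficients of $\cC$, with the product $(fg)(u)=(f\o g)(J^{-1}\Delta(u)J)$. Let $H_0$ be the subgroup of the maximal torus on which $\alpha=T\alpha$ for all $\alpha\in\Ga_1$, and put $H=H_0\times H_0$.
\end{defe}

Then $A$ is a Hopf algebra, and $H$ acts on it by left and right translations, which are algebra automorphisms. For $G=GL(n)$, the main theorem of \cite{S} says that $A$ is the quantum group of the GGS $R$-matrix, up to the order of the tensor factors.

\subsection{Twisted reflection equation algebras}

Let $K\subset\Ga$, let $\La'\subset\Z\Ga$ be a lattice containing $K$, and let $\theta$ be an isometry of $\La'$ which permutes $K$. For $V\in\cC(\La',K)$, let $\theta V$ be the same space, with the weights and the generators relabelled by $\theta$. Put
\[
B(\La',K,\theta)=\bigoplus_\la\,(\theta V_\la)^*\o V_\la\ \in\ \cC(\La',K).
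\]
This is the space of matrix coefficients of $\cC(\La',K)$, so $\xi\o v\in(\theta V)^*\o V$ defines an element of it for any finite-dimensional $V$. We give it the product
\begin{equation}\label{star}
(\xi\o v)*(\xi'\o v')=c\bigl((\xi\o v)\o\xi'\bigr)\o v'\ \in\ \theta(V\o V')^*\o V\o V'.
\end{equation}
For $\theta=1$ this is the reflection equation algebra \cite{M}, which is essentially the ad-finite part of the quantized enveloping algebra \cite{Jo}. For twisted versions see \cite{DM}.

We write $\Spec B$ for the set of invariant ideals of this algebra which are prime among invariant ideals, with the Zariski topology. The space $H$-$\Spec A$ is defined in the same way. The invariant elements of $B$ form a central subalgebra $\C[\La'^{\theta}]^{W_K^\theta}$, where $W_K^\theta$ is the centralizer of $\theta$ in $W_K$ (Section \ref{fin}). Its maximal spectrum is the variety of closed $\theta$-twisted conjugacy classes in the reductive group with root datum $(\La',K)$.

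\subsection{The main theorem}

\begin{defe}
Let $\mathcal W$ be the set of pairs $y=(y_1,y_2)\in W\times W$ such that $y_1\Ga_1$ and $y_2\Ga_2$ consist of negative roots. For $y\in\mathcal W$ put
\[
\theta_y=y_1T^{-1}y_2T .
\]
This is defined on those $x\in\Z\Ga_1$ with $y_2Tx\in\Z\Ga_2$. Let $\La_y$ be the largest lattice which $\theta_y$ maps onto itself, and let $\Ga_y=\Ga\cap\La_y$. Put $B_y=B(\La_y,\Ga_y,\theta_y)$, and let $\mathbb T_y$ be the corresponding variety of closed twisted conjugacy classes.
\end{defe}

\begin{note}\label{ht}
Neither $-y_2T$ nor $-y_1T^{-1}$ lowers the height of a positive root, and $\theta_y$ has finite order on $\La_y$. Hence $-y_2T\Ga_y\subset\Ga_2$, and $\theta_y$ permutes $\Ga_y$.
\end{note}

A prime ideal $\fp$ of $A$ is {\sl rational} if the Goldie quotient ring of $A/\fp$ has center $\C$.

\begin{thm}\label{mt}
For every triple $T$ and every $\zeta$, the following hold.

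(i) The space $H$-$\Spec A$ is a disjoint union of locally closed subsets indexed by $\mathcal W$. The subset indexed by $y$ is homeomorphic to $\Spec B_y$.

(ii) The algebra $A$ is noetherian and satisfies the Dixmier-Moeglin equivalence: a prime ideal is primitive iff it is rational iff it is locally closed in $\Spec A$.

(iii) There is a surjection with finite fibers
\[
(\Prim A)/H\longrightarrow\bigsqcup_{y\in\mathcal W}\mathbb T_y .
\]
The fiber over $\chi\in\mathbb T_y$ is in bijection with the set of $\fp\in\Spec B_y$ containing $\chi$. It is a single point for $\chi$ outside a countable union of proper subvarieties.
\end{thm}

For the trivial triple, $\mathcal W=W\times W$ and $B_y=\C$, and we recover the theorem of Joseph and Hodges-Levasseur-Toro. Part (ii) confirms for these algebras the conjecture of Bell and Leung \cite{BL} on noetherian Hopf algebras of finite Gelfand-Kirillov dimension. We do not determine the closure relations between strata, or the sizes of the special fibers in (iii).

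\begin{exam}
The Cremmer-Gervais triple for $GL(n)$ or $SL(n)$ is given by $T\alpha_i=\alpha_{i+1}$ for $1\le i\le n-2$. Here no twisting occurs.

\begin{prop}\label{cg}
For the Cremmer-Gervais triple there are $n^2$ strata. For each $m=0,\dots,n-1$, there are $2(n-m)-1$ of them for which $B_y$ is the untwisted reflection equation algebra of $PGL(m)$. Here that algebra means $\C$ if $m\le1$.
\end{prop}
\begin{proof} See Appendix A. \end{proof}
\end{exam}

\section{Proof of the main theorem}

\subsection{Commutative algebras and their ideals}\label{com}

\begin{ov}
We will replace $A$ by algebras which carry an action of $U\o U$ and are commutative in the braided sense. These play the role of $G\times G$-varieties. In this section we collect ways of changing such an algebra while keeping track of its ideals.
\end{ov}

\begin{ntn}
In Sections \ref{com}--\ref{rec}, $(\La,\Ga)$ is an arbitrary root datum with a form. An {\sl ideal} is always two-sided, stable under the Hopf algebra which is acting, and homogeneous for any grading that has been specified. {\sl Prime} means prime among such ideals. We write $\Id(R)$ for the set of ideals of $R$ and $\Spec R$ for the set of primes.
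\end{ntn}

\begin{defe}
An {\sl embedding} $\Id(R')\to\Id(R)$ is an injective map which preserves arbitrary intersections, and under which an ideal is prime iff its image is. We write $\cong$ for a bijective embedding.
\end{defe}

An embedding maps $\Spec R'$ homeomorphically onto its image, since among the ideals whose image contains a given ideal there is a smallest one.

Let $\cD=\cC\bx\cC$ be the category of $U\o U$-modules. We call the two copies of $U$ the first and second {\sl sides}. We give $\cD$ the braiding $b$ which is the inverse of $c$ on the first side and $c$ on the second. An algebra in $\cD$ with multiplication $m$ is {\sl commutative} if $mb=m$. The tensor product $X\o Y$ of two algebras has multiplication $(m\o m)(1\o b_{Y,X}\o1)$. It is isomorphic to $Y\o X$ formed with the inverse braiding, so we may write either factor first.

Let $Y^\tau$ denote $Y$ with its sides exchanged. Then $(X\o Y)^\tau\simeq Y^\tau\o X^\tau$. Let $Y\mapsto Y^\n$ be the functor $\cD\to\cC$ given by $V'\bx V\mapsto V'\o V$, made monoidal by $1\o c\o1$. If $X_1,X_2$ are algebras in $\cD$, then
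\begin{equation}\label{regroup}
X_1\o X_2\simeq(X_1^\tau\bx X_2)^\n .
\end{equation}
Here the right side is formed for the product of two root data. If $V_i'\bx V_i$ is a summand of $X_i$, the corresponding summand of $X_1^\tau\bx X_2$ has first side $V_1\bx V_2'$ and second side $V_2\bx V_1'$. The isomorphism is the braiding of $V_1'$ with $V_2'$.

\begin{defe}
Let $\cO=\bigoplus_\la V_\la^*\bx V_\la$, with product $(\xi\bx v)(\xi'\bx v')=c(\xi\o\xi')\bx(v\o v')$. A {\sl partial isometry} consists of a subset $I\subset\Ga$, a lattice $\La'\subset\La$ containing $I$, and an isometric injection $\phi:\La'\to\La$ with $\phi I\subset\Ga$. We write $\cO(\La',I,\phi)$, or $\cO(\phi)$, for the algebra $\cO$ of $\cC(\La',I)$ with its first side relabelled by $\phi$.
\end{defe}

Thus $\cO(\theta)^\n=B(\La',K,\theta)$. We use the following standard properties of $\cO$.
\begin{itemize}
\item[(O1)] It is commutative. A nonzero subspace which is a submodule for one side generates $\cO$ as a left or right ideal.
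\item[(O2)] The evaluation map $\cO^\n\to\C$ is an algebra homomorphism.
\item[(O3)] Using the inverse braiding in the product of $\cO$ gives an isomorphic algebra, and so does exchanging the sides. The isomorphisms are given by the ribbon twist and the braiding. In particular $\cO(\phi)^\tau\simeq\cO(\phi^{-1})$.
\end{itemize}

\begin{lemma}\label{flip}
Let $X,Y$ be commutative algebras in $\cD$.

(i) If $N\subset X\o Y$ is a submodule and $M$ is a submodule of $X$ or of $Y$, then $MN=NM$.

(ii) $\Id(Y^\n)\cong\Id(\cO\o Y)$. This bijection preserves products up to their order, and sends $\fb^\n$ to $\cO\o\fb$ for $\fb\in\Id(Y)$.
\end{lemma}

\begin{proof}
(i) For $y\in Y$ we have $yn=mb(y\o n)$. This holds for $n\in X$ by definition, for $n\in Y$ by commutativity, and in general by the hexagon axiom. In the same way $nx=mb(n\o x)$ for $x\in X$.

(ii) The functor $\n$ has the right adjoint $V\mapsto(\C\bx V)\o\cO$, which is exact and faithful and preserves direct sums. It therefore gives a monoidal equivalence from $\cC$ to the category of $\cO$-modules in $\cD$, taking $Y^\n$ to $Y\o\cO$; see \cite[\S6]{BLV}. It does not matter whether this tensor product is formed with $b$ or with its inverse. Indeed, by commutativity the two multiplications differ by the braiding of $Y\o\cO$ with itself. So they have the same ideals, and multiply them in opposite orders.
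\end{proof}

For $I\subset\Ga$, let $P_I^+\supset U^{\ge0}$ and $P_I^-\supset U^{\le0}$ be the parabolic subalgebras. Given $\phi$, let $P=P^-_{\phi I}\o P^+_I$ act on $\cO(\phi)$ through its Levi quotient. The braiding $b_{Y,X}$ uses only the action of $U^{\le0}\o U^{\ge0}$ on $Y$. So for a commutative algebra $X\in\cD$, the product $X\o\cO(\phi)$ is an algebra in $P$-modules. The proof of Lemma \ref{flip}(i) shows that its $P$-submodules $N$ satisfy
\begin{equation}\label{norm}
XN=NX,\qquad\cO(\phi)N=N\cO(\phi).
\end{equation}
Likewise $\cO(\phi)\o X$ is an algebra in modules over $P^+_{\phi I}\o P^-_I$. Note \ref{grad} and Lemma \ref{ind} hold in this second situation too, with the same proofs.

\begin{note}\label{grad}
If $I\subset\La''\subset\La'$, then $\cO(\La',I,\phi)$ is strongly graded by $\La'/\La''$. By \eqref{norm}, taking the part of degree zero identifies the graded ideals of $X\o\cO(\La',I,\phi)$ with the ideals of $X\o\cO(\La'',I,\phi)$, and preserves products.
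\end{note}

Let $\Ind$ be the right adjoint of restriction from $\cD$ to $P$-modules. A character $e$ of $P$ is {\sl ample} if $\Ind e\ne0$ and $e$ is not orthogonal to any simple root outside the Levi. We use the following facts from \cite{APW}. The functor $\Ind$ takes simple modules to simple modules or zero, and $\Ind(V\o N)=V\o\Ind N$ for $V\in\cD$. If $N\to N'$ is a surjection of finite-dimensional $P$-modules and $e$ is ample, then for $n\gg0$ both of the following maps are onto:
\begin{equation}\label{serre}
\Ind(N\o e^n)\to\Ind(N'\o e^n)\to N'\o e^n .
\end{equation}

\begin{defe}
An algebra $Y\in\cD$ is {\sl induced from} $\cO(\phi)$ if it is a subalgebra of $\Ind\cO(\phi)$ with the following property. There is a unit $e\in\cO(\phi)$, spanning an ample character, such that $\Ind(Ne^n)\subset Y$ for every finite-dimensional submodule $N\subset\cO(\phi)$ and all $n\gg0$. We write $\pi:Y\to\cO(\phi)$ for the canonical map and put $\Sigma_n=\Ind(\C e^n)$.
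\end{defe}

Such a $Y$ is commutative, because $\pi\o\pi$ carries $b$ to the braiding of the Levi.

\begin{defe}
An ideal $\fa\subset X\o Y$ is {\sl $Y$-saturated} if, for every submodule $N$ and every nonzero $\fb\in\Id(Y)$, the inclusion $\fb N\subset\fa$ implies $N\subset\fa$.
\end{defe}

A prime is $Y$-saturated iff it meets $Y$ in zero.

\begin{lemma}\label{ind}
Let $Y$ be induced from $\cO(\phi)$, and let $X\in\cD$ be commutative. Every nonzero ideal of $Y$ contains $\Sigma_n$ for $n\gg0$. There is an embedding $\Id(X\o\cO(\phi))\to\Id(X\o Y)$ whose image is the set of $Y$-saturated ideals. The same holds if $Y$ and $\cO(\phi)$ carry an additional grading.
\end{lemma}

\begin{proof}
Let $V\in\cD$. For an invariant right $Y$-submodule $N\subset V\o Y$ put $f(N)=\pi(N)\cO(\phi)$. For a $P$-stable right submodule $N_0\subset V\o\cO(\phi)$ put $g(N_0)=(V\o Y)\cap\Ind N_0$. Then $f(N)\subset N_0$ iff $N\subset g(N_0)$. If $N_1\subset N_0$ is a finite-dimensional $P$-submodule, then for $n\gg0$ the module $\Ind(N_1e^n)$ lies in $g(N_0)$ and maps onto $N_1e^n$. Hence $fg=\mathrm{id}$.

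Next let $V'\subset gf(N)$ be a finite-dimensional submodule. Every element of $\cO(\phi)$ lies in $\pi(Y)e^{-k}$ for $k\gg0$. So there are $k$ and a finite-dimensional submodule $V''\subset N$ with $\pi(V')e^k\subset\pi(V'')$. By \eqref{serre}, for $n\gg0$,
\[
V'\Sigma_{k+n}\subset\Ind\bigl(\pi(V'')e^n\bigr)=V''\Sigma_n\subset N .
\]
Taking $V=\C$ and using (O1), we get the first claim. It also follows that $gf(N)=N$ when $N$ is saturated. Conversely $g(N_0)$ is saturated, since $V'\Sigma_n\subset g(N_0)$ gives $\pi(V')e^n\subset N_0$.

Now take $V=X$. Then $f$ and $g$ take ideals to ideals, and $f$ preserves products by \eqref{norm}. Since $f$ is surjective and left adjoint to $g$, the map $g$ is an embedding.
\end{proof}

For $K\subset\Ga$ and $V\in\cC$, let $V^K$ be the span of the Levi submodules of type $K$ generated by the highest weight vectors of $V$. Define $V_K$ in the same way with lowest weight vectors. Then $V^K\o V'^K\subset(V\o V')^K$, and on this subspace $c$ is the braiding of the Levi. The same holds for $V_K$.

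For $u\in W$ let $\dot u$ be Lusztig's braid operator. It commutes with all morphisms of $\cC$. If $\alpha$ and $u\alpha$ are simple, it intertwines $E_\alpha,F_\alpha$ with $E_{u\alpha},F_{u\alpha}$ \cite{Lu1}.

\begin{lemma}\label{braid}
If $uK\subset\Ga$, then $\dot u(v\o v')=\dot uv\o\dot uv'$ on $V^K\o V'^K$ and on $V_K\o V'_K$.
\end{lemma}

\begin{proof}
By \cite[5.3.4]{Lu1}, $\dot s_\alpha$ is multiplicative on two vectors which are both killed by $E_\alpha$, or both by $F_\alpha$. Let $s_\alpha u'$ be a terminal segment of a reduced word for $u$. Then $\gamma=u'^{-1}\alpha$ is a positive root with $u\gamma<0$, so $\gamma\notin\Z K$. If $v\in V_\la^K$ has weight $\nu$, then $\nu+\gamma$ is not a weight of $V_\la$, so $E_\alpha\dot u'v=0$. The first claim follows by induction along the word, and the second is symmetric.
\end{proof}

\subsection{The Bruhat stratification}\label{bru}

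\begin{ov}
We find the primes of $\cO$ under a parabolic subalgebra; they correspond to double cosets. We then show that the unipotent invariants of each quotient are, up to localization, an induced algebra for the Levi. This is what makes a recursion possible.
\end{ov}

In this section and the next the form on $\La$ is positive definite. Fix $I,I'\subset\Ga$, let $P=P^-_{I'}\o P^+_I$, and let $L$ be its Levi quotient. Put $P_0=U^{\le0}\o U^{\ge0}$. A nonzero vector is {\sl singular} if it spans a $P_0$-submodule. We call $w\in W$ {\sl minimal} if $wI$ and $w^{-1}I'$ consist of positive roots. For such $w$, a root $\alpha\in I$ with $w\alpha\in\Z I'$ has $w\alpha\in I'$, and similarly for $w^{-1}$ (Kilmoyer's lemma).

\begin{prop}\label{cells}
The $P$-primes of $\cO$ are ideals $\fp_w$, indexed by the minimal $w$. Each $\cO_w=\cO/\fp_w$ is an Ore domain. Its singular vectors have weights $(-w\nu,\nu)$. For dominant $\nu$ there is exactly one such vector $c_\nu$, up to a scalar.
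\end{prop}

\begin{proof}
{\it Step 1.} Let $z$ be a singular vector of weight $(-\mu,\la)$ in the quotient of $\cO$ by a $P_0$-ideal, and let $x$ have weight $(-\mu',\la')$. Commutativity gives
\[
zx=q^{(\la,\la')-(\mu,\mu')}xz .
\]
So if $\fp$ is a $P_0$-prime, then products of singular vectors in $\cO/\fp$ are nonzero. Taking $x=z$ gives $(\la,\la)=(\mu,\mu)$. Applying this to a product of two singular vectors gives $(\la,\la')=(\mu,\mu')$.

By (O1), the image of $V_\la^*\bx v_\la$ in $\cO/\fp$ is $D_\la^*$ for a nonzero $U^{\le0}$-submodule $D_\la\subset V_\la$. Its singular vectors have $\mu\in W\la$. Fix one of them with $\la=\la_0$ regular, and write $\mu=w\la_0$. For any other we get $(w\la_0,\mu)=(\la_0,\la)$, hence $\mu=w\la$. Therefore $D_\la=U^{\le0}v_{w\la}$ for all $\la$, where $v_{w\la}$ is the extremal vector.

{\it Step 2.} Conversely, take any $w\in W$ and define $D_\la$ by this formula. Since $D_{\la+\kappa}\subset D_\la\o D_\kappa$, the space $\fj^+=\bigoplus D_\la^\perp\bx v_\la$ is an ideal of $\cO^+=\bigoplus V_\la^*\bx v_\la$. Put $\fj_w=\fj^+\cO$, a $P_0$-ideal. Let $c_\la\in V_\la^*\bx v_\la$ be a nonzero vector of weight $(-w\la,\la)$. Then $c_\la c_\kappa\in\C^\times c_{\la+\kappa}$.

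We use a standard lifting property. Let $x$ be a weight vector in a $U^{\ge0}$-module $N$, and let $\kappa$ be sufficiently dominant. Then $N\o V_\kappa$ contains a vector $x\o v_\kappa+\sum x_i\o v_i$ which is killed by all $E_\alpha$ and has $x_i\in\sum_\alpha U^{\ge0}E_\alpha x$. We apply this on the second side, with $c_\kappa$ in the role of $v_\kappa$.

Suppose that $c_\la\in\fj_w$. Lifting a preimage of $c_\la$ in $\fj^+\o\cO$ and multiplying, we get $c_\la c_\kappa\in\fj^+\cO^+=\fj^+$, which is false. Hence
\[
\fp_w=\{x\in\cO\mid xc_\kappa\in\fj_w\text{ for some }\kappa\}
\]
is a $P_0$-ideal which contains no $c_\la$, and modulo which the $c_\la$ are regular. As $c_\la$ spans the socle of $D_\la^*$, the space $D_\la^*$ injects into $\cO/\fp_w$.

Let $z\in\cO/\fp_w$ be singular, with weight $\nu$ on the second side. By lifting, $zc_\kappa$ lies in $D^*_{\nu+\kappa}$ for large $\kappa$, so it is a nonzero multiple of $c_{\nu+\kappa}$. This proves the claims about singular vectors. It also shows that every $P_0$-ideal strictly containing $\fp_w$ contains some $c_\la$. So $\fp_w$ is $P_0$-prime, and the prime of Step 1 equals $\fp_w$.

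{\it Step 3.} Let $\partial$ be one of the $E_\alpha$ or $F_\alpha$ on one side. Let $\fq$ be a graded ideal and let $x,x'$ be weight vectors. Suppose that $i$ and $j$ are both minimal, or both maximal, such that $\partial^ix\notin\fq$ and $\partial^jx'\notin\fq$. By the $q$-Leibniz rule, $\partial^{i+j}(xx')$ is a nonzero multiple of $\partial^ix\,\partial^jx'$ modulo $\fq$.

Using maximal exponents repeatedly, we can turn a relation $xx'=0$ in $\cO/\fp_w$ into a relation between singular vectors. So $\cO/\fp_w$ is a domain. It has polynomial growth, hence is Ore. Using minimal exponents, we see that if $\cO/\fq$ is a domain, so is the quotient by the largest $\partial$-stable ideal in $\fq$. Iterating over the generators, the same holds for the largest $P$-stable ideal in $\fq$. By Zorn's lemma, every $P$-prime is the largest $P$-stable ideal in some $P_0$-prime. So its quotient is a domain, and it equals some $\fp_w$.

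{\it Step 4.} If $\fp_w$ is stable under $P^-_{I'}$, then $w\la$ is $I'$-dominant for all dominant $\la$, so $w^{-1}I'>0$. Conversely, let $w^{-1}I'>0$. Then $D_\la$ and $\fj_w$ are $P^-_{I'}$-stable. The largest $P^-_{I'}$-stable ideal in $\fp_w$ is then completely prime and contains $\fj_w$ but no $c_\la$, so it equals $\fp_w$. The two sides play symmetric roles, with $w$ replaced by $w^{-1}$. Hence $\fp_w$ is $P$-stable iff $w$ is minimal.
\end{proof}

Let $w$ be minimal and put $K=I\cap w^{-1}I'$. Let $\cO_w^{\rm inv}$ be the largest submodule of $\cO_w$ on which $P$ acts through $L$. It is a subalgebra, and it is the sum of the simple $L$-modules generated by singular vectors. Let $Y_\la$ be the one generated by $c_\la$, and let $Y_w$ be the sum of the $Y_\la$ over dominant $\la$.

\begin{prop}\label{Yw}
The space $Y_w$ is a subalgebra. As an $L$-module algebra it is induced from $\cO(\La,K,w)$, with respect to the parabolic subalgebra $P^+_{wK}\o P^-_K$ of $L$. If $x\in\cO_w^{\rm inv}$, then $c_\kappa x\in Y_w$ for sufficiently dominant $\kappa$.
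\end{prop}

\begin{proof}
A singular vector of $Y_\la Y_{\la'}$ has weight $(-w\nu,\nu)$, where $\nu=\la+\la'-\beta$ with $\beta\in\Z_{\ge0}I$ and $w\beta\in\Z I'$. By Kilmoyer's lemma $\beta\in\Z_{\ge0}K$. Since $\nu$ is $K$-dominant, it is dominant. So $Y_w$ is a subalgebra. For the last claim, let $N$ be the module generated by $x$. On the second side, all highest weights of $Y_\kappa\o N$ are dominant when $\kappa$ is large.

Let $Y'_\la\subset Y_\la$ be the sum of the weight spaces with weights in $(-w\la+\Z wK,\,\la+\Z K)$. It is the simple module generated by $c_\la$ under the Levi of type $(wK,K)$. Because $\beta\in\Z K$ above, $Y'=\bigoplus Y'_\la$ is a subalgebra, and the projection $\pi:Y_w\to Y'$ is multiplicative. This projection is linear over $P^+_{wK}\o P^-_K$.

The subalgebra $\bigoplus(V_\la^*)_K\bx V_\la^K$ of $\cO$ is the sum of the components of $\cO(\La,K,\mathrm{id})$ with $\la$ dominant. Apply $\dot w$ on the first side and pass to $\cO_w$. By Lemma \ref{braid} this map is multiplicative. It takes each summand isomorphically onto $Y'_\la$, since the image is simple and contains $c_\la$. Thus $Y'$ is the sum of the components of $\cO(\La,K,w)$ with $\la$ dominant, and $Y_\la=\Ind Y'_\la$. Finally take $e=\pi(c_\kappa)$, where $\kappa$ is the sum of the positive roots outside $\Z K$. This is ample, and $\la+n\kappa$ is dominant for every $K$-dominant $\la$ and $n\gg0$.
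\end{proof}

\subsection{The recursion}\label{rec}

\begin{ov}
For a partial isometry $\phi$ put $R(\phi)=\cO\o\cO(\phi)$, an algebra in modules over $P=P^-_{\phi I}\o P^+_I$. Over each Bruhat stratum we replace $R(\phi)$ by an algebra of the same kind for a smaller root datum. The process stops at a twisted reflection equation algebra.
\end{ov}

We keep the notation of Section \ref{bru}, with $I'=\phi I$.

\begin{lemma}\label{desc}
Put $R=\cO_w\o\cO(\phi)$ and $R'=Y_w\o\cO(\phi)$. Then $\fa\mapsto\fa\cap R'$ is a bijection from the $\cO_w$-saturated ideals of $R$ to the $Y_w$-saturated ideals of $R'$, under which primes correspond.
\end{lemma}

\begin{proof}
Let $\F\supset\F'$ be the skew fields of fractions of $\cO_w\supset Y_w$. The torsion submodule of the left $\cO_w$-module $R/\fa$ is graded. It is $P$-stable, because a relation $ax=0$ between weight vectors gives $a\,\partial x\in\cO_wx$. A finite-dimensional $P$-submodule of it has a nonzero annihilator, which is an ideal of $\cO_w$. So $\fa$ is saturated iff $\fa=\F\fa\cap R$. The same holds for $R'$ and $\F'$.

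Let $\fa'\subset R'$ be saturated. By \eqref{norm}, $\cO_w\fa'$ is an ideal of $R$. Its saturation $\F\fa'\cap R$ meets $R'$ in $\F'\fa'\cap R'=\fa'$. This proves surjectivity.

For injectivity we show that, for any ideal $\fa$, the space $\F\fa$ is spanned by $\fa\cap R'$. Let $\mathfrak n\subset P$ consist of the $u$ for which the image of $\Delta u$ in $P\o L$ is $u\o1$. By \cite{R}, $\mathfrak n$ is a subalgebra and $P=\mathfrak n\rtimes L$. Its augmentation ideal acts locally nilpotently, and its invariants in $\cO_w$ are $\cO_w^{\rm inv}$. It acts on $R$ through the first factor only.

Let $V\subset\cO(\phi)$ be a finite-dimensional submodule with a chosen basis, and put $\fa_V=\fa\cap(\cO_w\o V)$. Choose a subset of the coordinates which is a coordinate system on $\F\fa_V$. For each chosen coordinate, the elements of $\fa_V$ on which the other chosen coordinates vanish form a nonzero $\mathfrak n$-module. Pick a nonzero invariant in it. These invariants form a basis of $\F\fa_V$. By Proposition \ref{Yw}, multiplying them by some $c_\kappa$ puts them in $R'$.

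Suppose that $\fa$ is prime. Then $\fa\cap R'$ is prime, because $\fa'\mapsto\cO_w\fa'$ preserves products. Conversely, let $\fa$ be saturated with $\fa\cap R'$ prime, and let $\fa_1,\fa_2\supset\fa$ satisfy $\fa_1\fa_2\subset\fa$. Then $\fa_i\cap R'=\fa\cap R'$ for some $i$. So $\F\fa_i=\F\fa$, and $\fa_i=\fa$.
\end{proof}

\begin{prop}\label{strat}
Let $(\La',I,\phi)$ be a partial isometry such that $\La/\La'$ and $\La/\phi\La'$ are torsion-free. Let $v$ run over the elements of $W$ with $v^{-1}\phi I>0$. Let $\La_v\subset\La'$ and $K_v\subset I$ be the largest sublattice and the largest subset which $v^{-1}\phi$ maps onto themselves. Then there are embeddings
\[
\Id\bigl(B(\La_v,K_v,v^{-1}\phi)\bigr)\longrightarrow\Id(R(\phi)),
\]
and the images of the spectra are locally closed and partition $\Spec R(\phi)$.
\end{prop}

\begin{proof}
We use induction on $\operatorname{rank}\La+|\Ga|$. If $\La'=\La$ and $I=\Ga$, this is Lemma \ref{flip}(ii). Suppose not.

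By \eqref{norm}, a prime of $R(\phi)$ meets $\cO$ in one of the primes $\fp_w$. The primes with a given $w$ form a locally closed set, and they are the $\cO_w$-saturated primes of $\cO_w\o\cO(\phi)$. By Lemma \ref{desc}, Proposition \ref{Yw} and Lemma \ref{ind}, the $\cO_w$-saturated ideals correspond to the ideals of $\cO(\La,K,w)\o\cO(\phi)$, taken with respect to $P^+_{wK}\o P^-_K$.

These ideals are graded by $\La/\phi\La'\times\La/\La'$, and $\cO(\phi)$ has degree zero. So by Note \ref{grad} we may replace the lattice $\La$ in the first factor by $\La'\cap w^{-1}\phi\La'$. Exchanging the sides now gives $\cO(\phi^{-1})\o\cO(w^{-1})$. After relabelling the second side by $\phi^{-1}$, this becomes $R(w^{-1}\phi)$ for the root datum $(\La',I)$, where $w^{-1}\phi$ has domain
\[
\La''=\{x\in\La'\mid w^{-1}\phi x\in\La'\},\qquad I''=\{\alpha\in I\mid w^{-1}\phi\alpha\in I\}.
\]
The torsion hypothesis is inherited, and $w^{-1}\phi I''=K$. By induction, the strata over $w$ are indexed by the $v'\in W_I$ with $v'^{-1}K>0$.

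Every $v$ with $v^{-1}\phi I>0$ factors uniquely as $wv'$, with $w$ minimal and $v'$ of this form. We have $v^{-1}\phi=v'^{-1}(w^{-1}\phi)$. Since $v'$ preserves $\La'$ and $\Z I$, we get $\La_v\subset\La''$, and by Kilmoyer's lemma $K_v\subset I''$. So the data attached to $v$ and to $v'$ agree.
\end{proof}

\subsection{The ideals of $A$}

\begin{ov}
We now bring $A$ into this framework. Theorem \ref{ess}(b) gives a homomorphism from an induced algebra $X$ to $A$, which becomes an isomorphism onto a large subalgebra when one element is inverted. This quantizes the \'etale map from $G$ to the quotient of its double by the dual group. The $H$-stable ideals of $A$ then become ideals of $X\o X$.
\end{ov}

First we enlarge $G$ to $G\times\C^\times$. Call the new character $\delta$, and extend $\zeta$ by $\zeta(\delta,\nu)=-\zeta(\nu,\delta)=(2\rho,\nu)$. The new algebra is a skew Laurent ring $A[d^{\pm1}]$, where $d$ is the matrix coefficient of $\delta$. Conjugation by $d$ is an element of the old group $H$, since $(\rho,\alpha-T\alpha)=0$. So the $H$-stable ideals and their products have not changed. Now extend $T$ to
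\[
\tilde\La=\Z\Ga_1\oplus\Z\,2\rho,\qquad T(2\rho)=2\rho+\delta .
\]
Then $(\tilde\La,\Ga_1,T)$ is a partial isometry, $1-T$ is injective on $\tilde\La$, and \eqref{zeta} holds for all $\mu\in\tilde\La$. Modulo $\delta$, this $T$ agrees with the one used to define $J_0$. We also fix a linear function $\eta:\La\to\Z$ which vanishes on the characters of $G$ and has $\eta(T\alpha-\alpha)>0$ for $\alpha\in\Ga_1$. It exists by nilpotency.

The twist $J$ is a monoidal equivalence between $\cC$ and the category of $A$-comodules. By Theorem \ref{ess}(a), it also twists the categories of modules over $P^+_{\Ga_1}$ and over $P^-_{\Ga_2}$. We transport all algebras along these equivalences. The $R$-matrix becomes $\cR^J=(J^{21})^{-1}\cR J$, with first leg in $P^+_{\Ga_1}$ and second leg in $P^-_{\Ga_2}$.

A right $A$-module structure on a space $V$ is given by operators on the spaces $V\o M$, for $M\in\cC$. A $P^+_{\Ga_1}$-module $V$ gives an $A$-module $V^+$ through $\cR^J_{V,M}$. A $P^-_{\Ga_2}$-module $V$ gives an $A$-module $V^-$ through $(\cR^J_{M,V})^{-1}$. The formula $(V'\bx V)^\n=V'^-\o V^+$ therefore defines a monoidal functor from modules over $P^-_{\Ga_2}\o P^+_{\Ga_1}$ to $A$-modules. On $\cD$ it lifts to the usual braided functor to Yetter-Drinfeld modules over $A$.

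\begin{lemma}\label{char}
Evaluation defines an $A$-linear algebra homomorphism $k:\cO(T)^\n\to\C$.
\end{lemma}

\begin{proof}
Let $N,N'\in\cC(\tilde\La,\Ga_1)$, and let $TN,TN'$ be their relabellings. By Theorem \ref{ess}(b) and \eqref{zeta},
\[
J_{TN,M}=(\cR J)_{N,M},\qquad J_{M,N}=(\cR J)_{M,TN}
\]
for any module $M$ on which the relevant legs act. Consequently
\[
J_{TN,TN'}=(\cR J)_{N,TN'}=J_{N,N'},\qquad \cR^J_{N,M}=(\cR^J_{M,TN})^{-1}.
\]
By the first identity, both sides of $\cO(T)$ are transported into the same twist of $\cC(T\tilde\La,\Ga_2)$. By the second, with $M=TN'$, the algebra $\cO(T)^\n$ is formed with the inverse braiding of that category. So (O2) and (O3) give a multiplicative evaluation $k$, which is a morphism in that category. The second identity with $M\in\cC$ says that $N^+=(TN)^-$. Hence $k$ is $A$-linear.
\end{proof}

Let $X=\Ind\cO(T)$. Write $V(\mu)$ for the simple module with lowest weight $\mu$. Then $X$ is the sum of the modules $X_\mu=V(T\mu)^*\bx V(\mu)$, over the $\mu\in\tilde\La$ such that $\mu$ and $T\mu$ are antidominant. We give $X_\mu$ degree $n$ if $\mu\in\Z\Ga_1-2n\rho$. The algebra $X$ is induced from $\cO(T)$. For $e$ we take the component where $-\mu$ is the sum of the positive roots outside $\Z\Ga_1$.

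With its regular right coaction and its adjoint right action, $A$ is a commutative algebra in Yetter-Drinfeld modules. By Lemma \ref{char}, $j(x)=k\pi(x_{(0)})x_{(1)}$ is a morphism of Yetter-Drinfeld algebras $X^\n\to A$. Left translation by $H_0$ defines a strong grading of $A$ by $\La/(1-T)\Z\Ga_1$. Let $A'$ be the part with degrees in $\Z\delta$. It is spanned by the matrix coefficients $\xi\o v$ for which $\xi$ is supported on weights in $(1-T)\tilde\La$.

\begin{lemma}\label{loc}
The map $j$ is a graded injection into $A'$. Its image contains $d$, and $A'=\bigcup_nj(X)d^{-n}=\bigcup_nd^{-n}j(X)$.
\end{lemma}

\begin{proof}
Let $M$ be a simple module. On isotypic components, $j$ is the map
\[
\bigoplus_\mu\Hom(M,X_\mu^\n)\to M^*,\qquad\Phi\mapsto k\pi\Phi .
\]
View $k\pi$ as a functional on the untwisted module $V(T\mu)^*\o V(\mu)$. By Theorem \ref{ess}(a), it is supported on the weights $(1-T)(\mu+\beta)$ with $\beta\in\Z_{\ge0}\Ga_1$. Its part with $\beta=0$ is a nonzero multiple of the coefficient of the highest vector tensored with the lowest vector. So the map above is block triangular with respect to $\eta$, and its diagonal blocks are the maps
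\[
\Hom\bigl(M,V(T\mu)^*\o V(\mu)\bigr)\to M[\mu-T\mu]^*
\]
given by that coefficient. These are injective, and they are bijective when $\mu$ and $T\mu$ are sufficiently antidominant \cite[23.3]{Lu1}. Distinct $\mu$ give distinct weights $\mu-T\mu$, so $j$ is injective. The case $\mu=-2\rho$ gives $d\in j(X)$. Multiplication by $d^n$ replaces $M$ by $M\o\delta^n$ and $\mu$ by $\mu-2n\rho$. Only finitely many $\mu$ are relevant for a given $M$, so the last claim follows.
\end{proof}

\begin{prop}\label{red}
Consider the root datum $(\Z\Ga\oplus\Z\Ga,\,\Ga\sqcup\Ga)$. Put $\Ga_i^*=-w_0\Ga_i$, $I=\Ga_1\sqcup\Ga_2^*$ and $\La'=\Z I$, and let
\[
\phi(x_1,x_2)=(w_0T^{-1}w_0x_2,\ Tx_1).
\]
Then $\Id(A)\cong\Id(R(\phi))$, where $\Id(A)$ is the set of $H$-stable ideals.
\end{prop}

\begin{proof}
{\it Step 1.} Form the braided square $A\o A$ in Yetter-Drinfeld modules. The map $\mathrm{id}\o\varepsilon:A\o A\to A$ is an algebra homomorphism. By the Hopf module theorem, it identifies the subcomodules which are right $A$-submodules with the subspaces $\fa\subset A$. The inverse sends $\fa$ to the span of the elements $a_{(1)}\o S(a_{(2)})a'$ with $a\in\fa$ and $a'\in A$. Under this bijection Yetter-Drinfeld ideals correspond to two-sided ideals. Left translations on the two factors correspond to left and right translations on $A$. So $\Id(A)\cong\Id(A\o A)$, where ideals on the right are graded in each factor. Since the grading is strong, $\Id(A\o A)\cong\Id(A'\o A')$.

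{\it Step 2.} Every bigraded Yetter-Drinfeld submodule of $X^\n\o X^\n=(X\o X)^\n$ is a $U\o U$-submodule. This may be checked before twisting. The diagonal matrix coefficient of a lowest weight vector of weight $\nu$ acts on a vector of weight $(\mu',\mu)$ by $q^{(\nu,\mu-\mu')}$. So the submodule is graded by the weights of both sides. It is then stable under each of the two terms of $\Delta E_\alpha$ and of $\Delta F_\alpha$.

{\it Step 3.} Each factor $A'$ commutes with all Yetter-Drinfeld submodules of $A'\o A'$, as in Lemma \ref{flip}(i). So extension of ideals from $X\o X$ to $A'\o A'$ preserves products. By Lemma \ref{loc}, contraction is therefore an embedding $\Id(A'\o A')\to\Id(X\o X)$. Its image consists of the ideals $\fa$ modulo which $d\o1$ acts injectively on the left and $1\o d$ acts injectively on the right.

These are exactly the ideals which are saturated for both factors $X$. Indeed, a nonzero graded subcomodule of $A'$ generates $A'$ as a one-sided ideal. So every nonzero ideal of $X$ contains a power of $d$, which gives one inclusion. For the other, let $N$ be a finite-dimensional submodule of $\fa A'\cap(X\o X)$. Then $\{x\in X\mid Nx\subset\fa\}$ is an ideal containing a power of $d$, so saturation gives $N\subset\fa$. The left side is treated in the same way.

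{\it Step 4.} The weight $\delta$ is recorded by the degree, so we may regard $X$ as a graded algebra with weights in $\Z\Ga$. The subalgebra $\bigoplus(V(T\mu)^*)^{\Ga_2}\bx V(\mu)_{\Ga_1}$ of $X$ is mapped injectively to $\cO(T)$ by $\pi$. Let $u_i$ be $w_0$ times the longest element of $W_{\Ga_i}$. By Lemma \ref{braid}, $\dot u_2\bx\dot u_1$ maps this subalgebra isomorphically onto
\[
X'=\bigoplus(V(T\mu)^*)_{\Ga_2^*}\bx V(\mu)^{\Ga_1^*}.
\]
So $X'$ is a subalgebra of $\cO(u_2Tu_1^{-1})=\cO(w_0Tw_0)$. The projection $X\to X'$ is multiplicative, because all $\mu$ of a given degree are congruent modulo $\Z\Ga_1$. Comparing simple summands, we see that $X$ is induced from $\cO(w_0Tw_0)$ with respect to $P^+_{\Ga_2^*}\o P^-_{\Ga_1^*}$.

Hence $Y=X^\tau\bx X$ is induced, with respect to $P^-_{\phi I}\o P^+_I$, from a $\Z^2$-graded algebra $\cO(\tilde\phi)$ whose part of degree zero is $\cO(\phi)$. By \eqref{regroup} and Lemma \ref{flip}(ii), $\Id(X\o X)\cong\Id(\cO\o Y)$. Every nonzero ideal of $Y$ contains some $\Sigma_n^\tau\bx\Sigma_n$. So the ideals found in Step 3 correspond to the $Y$-saturated ones. Lemma \ref{ind} and Note \ref{grad} finish the proof.
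\end{proof}

\subsection{Finiteness over a central character}\label{fin}

\begin{ov}
It remains to study $B=B(\La,\Ga,\theta)$; here we reuse the letters $\La,\Ga,W,U$ for an arbitrary root datum with positive definite form. We embed the ideals of $B$ with a given central character into the submodules of a module of finite length. The main tool is an averaging operator built from the Weyl denominator.
\end{ov}

Let $Q$ be the algebra of matrix coefficients of $U^{\ge0}$-modules, with its ordinary product. Restriction $B\to Q$ is onto, and it makes $Q$ a $U^{\ge0}$-module. For each $\mu\in\La$ the algebra $Q$ contains a unit $e^\mu$, the coefficient of a character, and $Q=\bigoplus_{\mu,\beta}e^\mu(U^+_\beta)^*$. The summand $(\mu,\beta)$ has weight $(1-\theta)\mu-\theta\beta$. So the invariants of $Q$ form the algebra $\Theta=\C[\La^\theta]$. We restrict elements of $Q$ to the maximal torus after translating by the pivotal element, so that quantum traces become traces. We scale $e^\mu$ accordingly.

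The algebra $Z$ of invariants of $B$ is spanned by the twisted quantum characters $z_V$ of the simple modules $V\simeq\theta V$. We use Jantzen's twisted character formula \cite{Ja}. It shows that restriction identifies $Z$ with $\Theta^{W^\theta}$, and that for $V$ with lowest weight $-\la$,
\begin{equation}\label{wcf}
\mathsf D\,z_V=\sum_{w\in W^\theta}\epsilon(w)e^{-w\cdot\la},\qquad
\mathsf D^{-1}=\sum_{\beta=\theta\beta}\Tr(\theta|U^+_\beta)\,e^\beta .
\end{equation}
Here $w\cdot\la=w(\la+\rho)-\rho$, $\epsilon$ is the sign character of $W^\theta$, and $\mathsf D\in\Theta$ is defined by the case $\la=0$.

\begin{defe}
A {\sl $\theta$-module} is a $U^{\ge0}$-module $N$ with a right action of $Q$, such that the maps $(\theta V)^*\o N\o V\to N$, $\xi\o n\o v\mapsto n\cdot(\xi\o v)$, are $U^{\ge0}$-linear.
\end{defe}

For example $Q$ is a $\theta$-module. Formula \eqref{star}, with $n$ in place of $\xi\o v$, makes every $\theta$-module $N$ a right $B$-module. For $M\in\cC$, the product $N\o M$ is a $\theta$-module, where $V$ is moved past $M$ by $c_{V,M}^{-1}$.

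The action $N\o B\to N$ is a morphism of $\theta$-modules. Indeed, the two composites in question are the actions of coefficients of $V\o V'$ and of $V'\o V$, with $V'\in\cC$. These are identified by the $U^{\ge0}$-linear map $c_{V,V'}$. In particular $Z$ acts on $N$ by endomorphisms. The same computation, with $U$ and $B$ in place of $U^{\ge0}$ and $Q$, shows that $Z$ is central in $B$.

The algebra $\Theta$ also acts on $N$ by natural endomorphisms: $e^\mu n=q^{(\mu,\nu)}n\cdot e^\mu$ for $n$ of weight $\nu$. On $N\o M$ it acts on the first factor. On $Q$ it acts by left multiplication, and $Z$ acts through its inclusion in $\Theta$. If $n$ has weight $\nu$ and is killed by all $E_\alpha$, then \eqref{star} gives
\begin{equation}\label{hc}
n*z=z^{(\nu)}n,\qquad\text{where }\Bigl(\sum a_\mu e^\mu\Bigr)^{(\nu)}=\sum a_\mu q^{-2(\nu,\mu)}e^\mu .
\end{equation}
For a point $t$ of the torus $\operatorname{Max}\Theta$, define $tq^{-2\nu}$ by $p(tq^{-2\nu})=p^{(\nu)}(t)$.

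Fix a maximal ideal $\chi\subset Z$. The points over $\chi$ form a finite $W^\theta$-orbit. Choose $t$ in this orbit so that $tq^{-2\beta}$ lies outside it for all $0\ne\beta\in\Z_{\ge0}\Ga$. This is possible because $2\rho\in\La^\theta$, $(\beta,2\rho)>0$, and $q$ is not a root of unity.

\begin{lemma}\label{lift}
Let $N'\to N$ be a surjection of $\theta$-modules, let $M\in\cC$ be finite-dimensional, and let $f:M\to N$ be $U^{\ge0}$-linear. Then $pf$ lifts to $N'$ for some $p\in\Theta$ with $p(t)\ne0$.
\end{lemma}

\begin{proof}
Tensoring with $M^*$, we may assume that $M=\C$. Lift $f(1)$ to a vector $n$ of weight zero. The module $N_1=\sum_\alpha U^{\ge0}E_\alpha n$ has a composition series with nonzero weights $\beta_1,\dots,\beta_l\in\Z_{\ge0}\Ga$. Choose $z_i\in Z$ with $z_i(t)\ne z_i^{(\beta_i)}(t)$. Let $a$ be the product of the endomorphisms $x\mapsto x*z_i-z_i^{(\beta_i)}x$. By \eqref{hc}, the $i$-th factor kills the $i$-th subquotient of $N_1\cdot Q$. So $aN_1=0$ and $an$ is invariant. It maps to $pf(1)$, where $p=\prod(z_i-z_i^{(\beta_i)})$.
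\end{proof}

Let $\Ind$ now denote induction from $U^{\ge0}$ to $U$. Then $\Ind Q$ is a right $B$-module in $\cC$, and its space of invariants is $\Theta$.

\begin{lemma}\label{avg}
There is a map $r:\Ind Q\to B$ of right $B$-modules in $\cC$ such that $r(p\Theta)\not\subset\chi$ whenever $p(t)\ne0$.
\end{lemma}

\begin{proof}
Let $h$ be the invariant functional on $\Ind Q$ which sends $p\in\Theta$ to the constant term of $\mathsf Dp$. By \eqref{wcf}, its pullback to $B$ is the Haar functional. For a submodule $N\subset B$, the spaces $N*B$ and $N\cdot B$ coincide. Hence $h(a*a')$ pairs the component of $B$ attached to $V_\la$ perfectly with the one attached to $V_\la^*$, and is zero on other pairs of components. We define $r$ by
\[
h(r(x)*a)=h(x*a),\qquad a\in B .
\]
This makes sense, and gives a map of $B$-modules in $\cC$, provided that $h(x*a)$ vanishes for $a$ in all but finitely many components.

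To prove this, let $f:M\to Q$ be $U^{\ge0}$-linear, with $M\in\cC$ finite-dimensional. Choose a finite-dimensional $U^{\ge0}$-module $N$ whose matrix coefficients include $f(M)$. Let $V$ be simple with lowest weight $-\la$. An invariant $\sum m_i\o a_i\in M\o(\theta V)^*\o V$ corresponds, through the braiding, to an intertwiner $\Phi:\theta V\to M\o V$. The value of $p=\sum f(m_i)*a_i$ at a torus element $s$ is
\[
p(s)=f\bigl(\Tr_V(s\Phi)\bigr)(s).
\]
We must show that $\mathsf Dp$ has no constant term for all but finitely many $\la$.

Take the BGG resolution $C_\bullet\to V$ \cite{HK}. Its terms are sums of Verma modules with lowest weights $-w\cdot\la$, so they are projective as graded $U^{\ge0}$-modules. Lift $\Phi$ to $U^{\ge0}$-linear maps $\Phi_i:\theta C_i\to M\o C_i$. Then $\Tr_V(s\Phi)$ is the alternating sum of the formal series $\Tr_{C_i}(s\Phi_i)$. By projectivity, $(f\o1)\Phi_i$ lifts to a map into $(\theta N)^*\o N\o C_i$. This gives $\psi_i:\theta(N\o C_i)\to N\o C_i$ with
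\[
\Tr(s\psi_i)=f\bigl(\Tr_{C_i}(s\Phi_i)\bigr)(s).
\]
The module $N\o C_i$ is free over $U^+$, and $\psi_i$ is triangular with respect to the heights of its generators. So $\Tr(s\psi_i)$ is $\mathsf D^{-1}$ times the trace on the space of generators. Therefore every exponent of $\mathsf Dp$ has the form $\nu-w\cdot\la$, with $\nu$ a weight of $N$. This is zero for only finitely many $\la$, as required.

The restriction $r:\Theta\to Z$ is $Z$-linear, and $r(1)=1$. By \eqref{wcf}, $r(e^{w\cdot\mu})=\epsilon(w)r(e^\mu)$ for $w\in W^\theta$. So $r$ modulo $\chi$ is a nonzero functional on $\Theta/\chi\Theta$ which is anti-invariant under the dot action. That action permutes the local components of $\Theta/\chi\Theta$ transitively. Hence the functional is nonzero on the component at $t$, where $p$ is a unit.
\end{proof}

\begin{prop}\label{duflo}
The set of primes of $B$ containing $\chi$ is finite and nonempty. It is a single point for $\chi$ outside a countable union of proper subvarieties.
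\end{prop}

\begin{proof}
The set is nonempty because $Z$ is a direct summand of the $Z$-module $B$. Let $\fa\supset\chi$ be an ideal, and write a bar for images in $Q$. Then $\bar\fa$ is the image of the morphism of $\theta$-modules $Q\o\fa\to Q$. We claim that, for a finite-dimensional submodule $M\subset B$,
\begin{equation}\label{inj}
p\bar M\subset\bar\fa\ \text{ and }\ p(t)\ne0\quad\Longrightarrow\quad M\subset\fa .
\end{equation}
By Lemma \ref{lift}, after changing $p$ the map $m\mapsto p\bar m$ lifts to $Q\o\fa$. Inducing, we get $p*M\subset(\Ind Q)*\fa$, and the same holds for every multiple of $p$. Applying $r$ gives $r(p\Theta)*M\subset\fa$. The claim now follows from Lemma \ref{avg}. So $\fa\mapsto\bar\fa$ is injective on the ideals containing $\chi$.

Next we show that the $\theta$-module $Q/\chi Q$ has finite length. Its weight spaces are finite-dimensional: the weight $(1-\theta)\mu-\theta\beta$ determines $(\beta,\rho)$, and for given $\beta$ it determines $\mu$ modulo $\La^\theta$. Any nonzero subquotient contains a $\Theta$-eigenvector which is killed by all $E_\alpha$. Let $\nu$ be its weight and $t'$ its eigenvalue. By \eqref{hc}, both $t'$ and $t'q^{-2\nu}$ lie over $\chi$. So $\nu$ lies in one of finitely many cosets of $(1-\theta)\La$. The units $e^\mu$ shift weights by $(1-\theta)\mu$. Hence every nonzero subquotient has a weight in a fixed finite set, and the length is finite.

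Thus chains of ideals containing $\chi$ have bounded length. Infinitely many primes would include infinitely many pairwise incomparable ones. Their successive intersections would decrease strictly, which is impossible.

Finally, outside a countable union of proper subvarieties, the equation $tq^{-2\nu}=wt$ forces $w=1$ and $(\nu,\La^\theta)=0$. Then $\Theta/\chi\Theta$ is reduced. Let $Q_t$ be the summand of $Q/\chi Q$ at $t$. A weight vector of $Q_t$ killed by all $E_\alpha$ has $(\nu,\rho)=0$, so it is a multiple of a unit $e^\mu$. Hence $Q_t$ is simple. If $\fa$ maps onto $Q_t$, then $\fa=B$ by \eqref{inj}. If it maps to zero, then $\fa=\chi B$, by \eqref{inj} applied to $\chi B$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{ov}
Part (i) of the main theorem follows by combining Propositions \ref{strat} and \ref{red}. For the other two parts we need two ring-theoretic lemmas. The second uses a counting device of the kind found in \cite{BLLM}.
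\end{ov}

\begin{lemma}\label{noe}
The algebra $A$ is noetherian.
\end{lemma}

\begin{proof}
Let $\xi\o v$ be a coefficient of $V_\la$, with $v$ of weight $\mu$ and $\xi$ supported on the weight $\mu'$. Give it the degree $l(\la,\rho)+\eta(\mu')-\eta(\mu)$. For a suitable large $l$ these degrees are nonnegative integers. By Theorem \ref{ess}(a) they define an algebra filtration, and $J_0-1$ does not contribute to the associated graded algebra. That algebra is generated by the coefficients of finitely many $V_\la$. They satisfy the standard $R$-matrix commutation relations, up to scalars coming from $\zeta$. It is therefore noetherian by \cite[I.8.17--I.8.18]{BG}, and so is $A$.
\end{proof}

\begin{lemma}\label{rat}
Let $R$ be a graded-prime algebra of countable dimension. Suppose that it has an uncountable family of nonzero graded ideals, any infinitely many of which have zero intersection. Then the extended centroid of $R$ contains a nonscalar element of degree zero.
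\end{lemma}

\begin{proof}
Some finite-dimensional subspace of a homogeneous component meets infinitely many of the ideals nontrivially. Choose one, $V$, of least dimension. Then $\dim V\ge2$. Fix $0\ne x\in V$ and a homogeneous $a\in R$, and consider the map $v\mapsto vax-xav$ on $V$. Its image has smaller dimension, so it meets only finitely many of the ideals. Hence its kernel meets infinitely many, and so equals $V$. Thus $vax=xav$ for all $v\in V$ and $a\in R$.

If $\sum a_ixa_i'=0$, it follows that $(\sum a_iva_i')Rx=0$, and so $\sum a_iva_i'=0$. Therefore $x\mapsto v$ extends to a bimodule map $RxR\to R$. For $v\notin\C x$ this is the required element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
(i) Apply Proposition \ref{strat} to the partial isometry $\phi$ of Proposition \ref{red}. The strata are indexed by the $v=(v_1,v_2)$ with $v_1^{-1}\Ga_1^*>0$ and $v_2^{-1}\Ga_2>0$. These correspond to the elements of $\mathcal W$ by $y_1=v_1^{-1}w_0$ and $y_2=w_0v_2^{-1}$. We have $v^{-1}\phi(x_1,x_2)=(\theta''x_2,\theta'x_1)$, where
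\[
\theta'=w_0y_2T,\qquad\theta''=y_1T^{-1}w_0,\qquad\theta''\theta'=\theta_y .
\]
So $\La_v=\La_y\oplus\theta'\La_y$, and by Note \ref{ht}, $K_v=\Ga_y\sqcup\theta'\Ga_y$. By \eqref{regroup},
\[
B(\La_v,K_v,v^{-1}\phi)\simeq\cO(\theta''^{-1})\o\cO(\theta').
\]
Relabelling the first side by $\theta''$ turns this into $\cO\o\cO(\theta_y)$ for the root datum $(\La_y,\Ga_y)$. By Lemma \ref{flip}(ii), it has the same ideals and primes as $B_y$. We obtain embeddings $\Id(B_y)\to\Id(A)$, and (i) follows.

(ii) By Lemma \ref{noe}, $A$ is noetherian, and it has countable dimension over $\C$. So every prime is an intersection of primitive ideals, locally closed primes are primitive, and primitive ideals are rational \cite[II.7]{BG}. Call an $H$-prime {\sl $H$-rational} if the $H$-invariants in the extended centroid of its quotient are the scalars. We use two theorems of Lorenz.
\begin{itemize}
\item The map $\fq\mapsto\bigcap_{h\in H}h\fq$ is a bijection from the $H$-orbits of rational primes to the $H$-rational $H$-primes \cite[Theorem 1]{Lo1}.
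\item A rational prime is locally closed iff its image is locally closed in $H$-$\Spec A$ \cite[Theorem 1]{Lo2}.
\end{itemize}

Let an $H$-prime $\mathfrak P$ correspond to $\fp\in\Spec B_y$, and let $Z$ be the algebra of invariants of $B_y$. Suppose that $\fp\cap Z$ is not maximal. Choose $z\in Z$ which is not a scalar modulo $\fp$. Then $B_y/\fp$ is a torsion-free $\C[z]$-module of countable dimension. It becomes free after inverting countably many of the elements $z-a$, $a\in\C$. For the remaining $a$, the ideals $\fp+(z-a)B_y$ strictly contain $\fp$, and any infinitely many of them intersect in $\fp$. Embeddings preserve these properties. So by Lemma \ref{rat}, $\mathfrak P$ is not $H$-rational.

Suppose instead that $\fp\cap Z$ is maximal. By Proposition \ref{duflo}, $\fp$ has finite closure in $\Spec B_y$, so it is locally closed. By (i), so is $\mathfrak P$. Thus every $H$-rational $H$-prime is locally closed. By Lorenz's theorems, every rational prime is locally closed.

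(iii) Every $H$-prime is an intersection of ideals $\bigcap_hh\fq$ with $\fq$ primitive. If it is locally closed, it equals one of them. With the proof of (ii), this identifies $(\Prim A)/H$ with the set of pairs $(y,\fp)$ for which $\fp\cap Z$ is maximal. Send such a pair to $\fp\cap Z\in\mathbb T_y$, and apply Proposition \ref{duflo}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{cg}}

Here $\Z\Ga_1$ consists of the vectors in $\Z^n$ with sum zero and support in $\{1,\dots,n-1\}$, and $T$ shifts the indices by one. The permutation $y_1$ is decreasing on $\{1,\dots,n-1\}$, so it is determined by $a=y_1(n)$. The permutation $y_2$ is decreasing on $\{2,\dots,n\}$, so it is determined by $b=y_2(1)$. Hence $|\mathcal W|=n^2$.

The map $T^{-1}y_2T$ sends the index $i$ to $n-i$ if $i\le n-b$, and to $n-i-1$ otherwise. It is undefined if the result is $0$. The permutation $y_1$ sends an index $j<n$ to $n+1-j$ if $j\le n-a$, and to $n-j$ otherwise. So $\theta_y$ comes from a partial injection of the indices. This injection fixes each $i\le m=\min(a-1,n-b)$, and it increases every other index on which it is defined.

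A vector with a nonzero coordinate beyond $m$ is therefore moved out of the domain by some power of $\theta_y$. So $\La_y$ consists of the vectors with sum zero and support in $\{1,\dots,m\}$, and $\theta_y$ is the identity on it. Finally, $a-1$ and $n-b$ range independently over $\{0,\dots,n-1\}$, and $2(n-m)-1$ such pairs have minimum $m$. \qed

\end{document}
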